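# Langlands duality for elliptic Cherednik algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof, Felder, Ma and Veselov obtained the elliptic Calogero–Moser system of a complex crystallographic reflection group from a sheaf of Cherednik algebras at a critical twist. They compared this with the Beilinson–Drinfeld construction of the quantum Hitchin system. We prove the duality theorem that this analogy calls for: for every group and all parameters, elliptic Cherednik algebras on dual abelian varieties are derived equivalent. The level is inverted, and the couplings undergo a finite Fourier transform.

At the critical level, the quantum Hamiltonians become functions on a space of opers. In the classical limit, dual Calogero–Moser systems are dual abelian fibrations. We also reduce the finite-dimensional representation theory of the Hecke algebras of these crystallographic groups, for torsion-free parameters, to that of rational Cherednik algebras.

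## 1. Introduction

### 1.1. Setting

Let $V$ be an $n$-dimensional Hermitian space, with form $(\,,)$ linear in the first argument. Let $G\subset U(V)$ be an irreducible finite reflection group preserving a cocompact lattice $\Gamma$. Put
$$\Gamma^\vee=\{\delta\in V:\operatorname{Im}(\delta,\Gamma)\subset\mathbb Z\},\qquad X=V/\Gamma,\qquad X^\vee=V/\Gamma^\vee .$$
Then $X$ and $X^\vee$ are dual abelian varieties. Let $\mathbf e\in\mathbb CG$ be the symmetrizing idempotent.

For a reflection $s\in G$, put $\zeta_s=\det s$ and $\alpha_s=(\,\cdot\,,\nu_s)$, where $\nu_s$ is a unit normal to $V^s$. Let $A_s$ be the covolume of the lattice $\alpha_s(\Gamma)\subset\mathbb C$. The components $T$ of $X^s$ are called *reflection hypertori*. They pair with the components $T^\vee$ of $(X^\vee)^s$ by
$$\chi_s(T,T^\vee)=\exp\big(2\pi i\operatorname{Im}(sy-y,x)\big),$$
where $x,y\in V$ lift points of $T,T^\vee$. This pairing is perfect (§3).

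The *elliptic Cherednik algebra* $H=H_{\hbar,\kappa,c}(X)$ is a sheaf of algebras on $X/G$ (§2). It depends on a Planck constant $\hbar\in\mathbb C$, a twist $\kappa\in\mathbb C$, and a $G$-invariant function $c(s,T)$. We normalize the twist so that the critical value of [EFMV] is $\kappa=0$. Define dual parameters by the linear bijection
$$\hbar^\vee=-\kappa,\qquad \kappa^\vee=\hbar,\qquad c^\vee(s,T^\vee)=\frac1{(\bar\zeta_s-1)A_s}\sum_{T\subset X^s}\chi_s(T,T^\vee)\,c(s,T).\tag{1}$$
Put $H^\vee=H_{\hbar^\vee,\kappa^\vee,c^\vee}(X^\vee)$. Write $D(H)$ for the derived category of quasi-coherent $H$-modules.

### 1.2. Results

**Theorem A (duality).** *For all $(\hbar,\kappa,c)$ there is an equivalence*
$$\Phi:D(H^\vee)\xrightarrow{\ \sim\ }D(H).$$
*It identifies the subcategories of bounded complexes with coherent cohomology. On underlying $\mathcal O$-modules it is the Fourier–Mukai transform.*

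Suppose that $G$ is a Weyl group and $X=E\otimes L$, where $E$ is an elliptic curve and $L$ is the cocharacter lattice of a simple algebraic group. Then $X^\vee=E\otimes L^*$ belongs to the Langlands dual group. The level $k=\kappa/\hbar$ goes to $-1/k$, as in quantum geometric Langlands duality. For $G=\{\pm1\}$, formula (1) is, up to sign, the transformation of Inozemtsev couplings noticed in [EFMV, Example 3.9].

At the critical level, $H^\vee$ is finite over its centre $Z^\vee$. The variety $Y^\natural=\operatorname{Spec}Z^\vee$ plays the role of the space of local systems. For $c=0$ it is the moduli space of flat line bundles on $X$, modulo $G$.

**Theorem B (opers).** *Let $(\hbar,\kappa)=(1,0)$. There is a closed subscheme $\mathrm{Op}\cong\mathbb A^n$ of $Y^\natural$ such that $\Phi$ identifies $\mathcal O(\mathrm{Op})$ with the algebra $\Gamma(\mathbf eH\mathbf e)$ of quantum Calogero–Moser Hamiltonians. For $\lambda\in\mathrm{Op}$, the eigenvalue system $H\mathbf e/H\mathbf e\,\mathfrak m_\lambda$ is the image under $\Phi$ of a $|G|$-dimensional module supported at $\lambda$.*

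For $\hbar=\kappa=0$ both sides are classical. Let $Y,Y^\vee$ be the spectra of the centres of $H,H^\vee$. The classical Hamiltonians of [EFMV] define a map $h:Y\to B=\operatorname{Spec}\Gamma(Y,\mathcal O)\cong\mathbb A^n$, and likewise $h^\vee:Y^\vee\to B^\vee$.

**Theorem C (dual abelian fibrations).** *Let $\hbar=\kappa=0$, and let $c$ be arbitrary.*

1. *The map $h$ is flat and projective with connected fibres. Its general fibre is a torsor under an abelian variety, and the Calogero–Moser flows on it are linear.*
2. *There is a canonical isomorphism $B\cong B^\vee$ over which $\Phi$ is linear. For every $b\in B$, including those with singular fibres, $D(H^\vee/\mathfrak m_bH^\vee)\cong D(H/\mathfrak m_bH)$.*
3. *For general $b$, the kernel of $\Phi$ gives a line bundle on $Y_b\times Y_b^\vee$ which identifies $Y^\vee_b$ with a component of $\operatorname{Pic}(Y_b)$. Thus the general fibres are torsors under dual abelian varieties.*
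4. *If $Y$ and $Y^\vee$ are smooth, then $D^b\mathrm{Coh}(Y^\vee)\cong D^b\mathrm{Coh}(Y)$.*

For the last result, let $X_{\rm reg}$ be the complement of the reflection hypertori. The pointwise stabilizer $G_T$ of $T$ is cyclic. Let $m_T$ be its order and $s_T$ its generator of determinant $e^{2\pi i/m_T}$.

Let $\sigma_T\in\pi_1^{\rm orb}(X_{\rm reg}/G)$ be the braid generator around $T$. On an equivariant local system near $T$, it acts by applying $s_T$ and then continuing back along the arc of angle $2\pi/m_T$. For $G$-invariant parameters $u_{T,j}\in\mathbb C^\times$, the *Hecke algebra* is
$$\mathscr H_u=\mathbb C[\pi_1^{\rm orb}(X_{\rm reg}/G)]\Big/\Big(\prod_{j=0}^{m_T-1}\big(\sigma_T-e^{2\pi ij/m_T}u_{T,j}\big)\Big).$$
At $u=1$ it is $\mathbb C[\Gamma\rtimes G]$. This family includes double affine Hecke algebras and the generalized ones of [EGO].

**Theorem D (Hecke algebras).** *Suppose the $u_{T,j}$ generate a torsion-free subgroup of $\mathbb C^\times$. Put $\hbar=1$, and define $\kappa,c$ from the logarithms of $u$ by (8) below. The category of finite-dimensional $\mathscr H_u$-modules is equivalent to*
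$$\bigoplus_{y\in X^\vee/G}\big\{\text{finite-dimensional }\mathsf H_{-\kappa,\,c^\vee_y}(G_y,V)\text{-modules on which }V^*\text{ is nilpotent}\big\}.$$
*Here $\mathsf H$ is the rational Cherednik algebra of the stabilizer $G_y$, and $c^\vee_y(s)$ is the value of $c^\vee(s,\cdot)$ on the component through $y$. An $\mathsf H$-module of dimension $d$ corresponds to an $\mathscr H_u$-module of dimension $[G:G_y]\,d$. In particular:*

* *If $\kappa\ne0$, nilpotence is automatic, and $\mathscr H_u$ has finitely many finite-dimensional irreducible modules.*
* *If $\kappa=0$, these modules have dimension at most $|G|$. They map finite-to-one onto the $2n$-dimensional variety $Y^\natural$. Each smooth point carries exactly one, of dimension $|G|$.*

### 1.3. Previous work

For $c=0$, Theorem A is the equivariant form of the transforms of Mukai, Laumon, Rothstein and Polishchuk–Rothstein [M, L, Ro, PR]. The closest further results I know are these.

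* Nevins [N] proved a Langlands equivalence for the quantum Calogero–Moser system of type $A$, in characteristic $p$ and over an open part of the Hitchin base.
* Groechenig [Gr] proved classical autoduality for Hilbert schemes of points on resolutions of $T^*E/\mathbb Z_m$. These are resolutions of our spaces for wreath products at $c=0$.
* In rank one there are related dualities of Arinkin [A] and Rains [Ra]. Argyres, Chalykh and Lü [ACL] described the rank one fibrations and found a duality of their Lax matrices.
* In type $A$, the level sets are described by Krichever's spectral curves [K]. For general root systems, Hurtubise and Markman [HM] asked how to compactify them as abelian varieties. Langlands duality of these systems is expected from gauge theory; see [BT].
* For Weyl groups, reductions like Theorem D are known [Ch, VV]. They use the commutative subalgebras of the Bernstein presentation, for which no analogue is known for general $G$.

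The duality theorems for Hitchin systems and for $\mathrm{Bun}_G$ [DP, GR], including the recent quantum version [O], concern unramified moduli spaces of reductive groups. They do not cover Cherednik algebras. We use the name "Langlands duality" by analogy and make no claim about $\mathrm{Bun}_G$.

To my knowledge, Theorem A, the dualities in Theorems B and C, and Theorem D are new outside the cases above.

The proof develops an observation in [EFMV, §5.1]: after their poles at the origin are corrected, the elliptic Dunkl operators of [BFV, EM] behave like classical rational Dunkl operators in the dynamical variable. We show that this is a local piece of an action of the whole dual Cherednik algebra.

## 2. Elliptic Cherednik algebras

Let $\mathcal M[p]$ be generated by the meromorphic functions $f(x)$ on $V$ and by commuting symbols $p_v$, linear in $v\in V$, with $[p_v,f]=\hbar\,\partial_vf$. The *order* of an element is its degree in $p$. The group $G$ acts by $g(f)(x)=f(g^{-1}x)$ and $g(p_v)=p_{gv}$. The lattice $\Gamma$ acts by
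$$\tau_\gamma f(x)=f(x+\gamma),\qquad \tau_\gamma p_v=p_v-\pi\kappa\,(v,\gamma).$$
Let $\mathcal D_{\rm rat}$ be the algebra of $\Gamma$-invariants. For Zariski open $U\subset X$, let $\mathcal D(U)$ consist of the invariants whose coefficients are holomorphic over $U$.

By Schur's lemma, $(\,,)$ is a multiple of a polarization. So multiples of logarithmic derivatives of theta functions give, near any point, sections
$$\xi_v=p_v+\rho_v(x),\qquad \partial_v\rho_{v'}=\partial_{v'}\rho_v .$$
Monomials in these form an $\mathcal O_X$-basis of $\mathcal D$. Thus $\mathcal D$ is a sheaf of twisted differential operators if $\hbar\neq0$, and the sheaf of functions on a twisted cotangent bundle if $\hbar=0$.

From now on, $U\subset X$ and $U^\vee\subset X^\vee$ denote $G$-invariant affine open sets. A *Dunkl operator on $U$ with symbol $v$* is an element
$$D=p_v+\rho+\sum_s\varphi_s\,s\ \in\ G\ltimes\mathcal D_{\rm rat}.$$
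Here $p_v+\rho\in\mathcal D(U)$, and $\varphi_s$ is regular on $U\setminus X^s$. Along the component $T$ lifted by $\{\alpha_s=a\}$, the function $\varphi_s$ must have polar part
$$\frac{c(s,T)\,\alpha_s(v)}{\alpha_s(x)-a}.$$
Such operators exist because $U$ is affine. The algebra $H(U)$ is generated by $\mathcal O(U)$, $G$ and the Dunkl operators. This is Etingof's sheaf [E], in the normalization of [EFMV, §6]. We use the following known facts.

**(F1)** *PBW theorem* [E]. For the order filtration, $\operatorname{gr}H=G\ltimes(\mathcal O_X\otimes SV)$.

**(F2)** *Completions* [E]. The completion of $H$ at the orbit of $x$ is a matrix algebra of size $[G:G_x]$ over the completed rational Cherednik algebra $\mathsf H_{\hbar,c_x}(G_x,V)$. The latter algebra is generated by $\mathbb C[V]$, $G_x$ and the operators $p_v+\sum_{s\in G_x}c_x(s)\alpha_s(v)\alpha_s^{-1}s$.

**(F3)** *The centre* [E; EG, Theorems 1.5–1.7 and 3.1]. Let $\hbar=0$, and let $Z$ be the centre of $H$. Then $Z\cong Z\mathbf e=\mathbf eH\mathbf e$ and $\operatorname{gr}Z=(\mathcal O_X\otimes SV)^G$. There is a Poisson bracket of degree $-1$ on $Z$. It induces the canonical bracket on $\operatorname{gr}Z$ and is symplectic over the free locus of $X$. On the smooth locus of $\operatorname{Spec}Z$, the sheaf $H\mathbf e$ is a vector bundle of rank $|G|$, and $H=\mathcal End(H\mathbf e)$.

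**(F4)** *Hamiltonians* [EFMV, Theorems 3.4, 6.1 and 6.3]. For $\kappa=0$, the Calogero–Moser Hamiltonians generate $\Gamma(\mathbf eH\mathbf e)$, and $\operatorname{gr}\Gamma(\mathbf eH\mathbf e)=(SV)^G$. For $\hbar=0$ they Poisson commute.

## 3. The Poincaré bundle and a Kronecker function

Sections of the Poincaré bundle $\mathcal P$ on $X\times X^\vee$ are functions with
$$F(x+\gamma,y)=e^{\pi(y,\gamma)}F(x,y),\qquad F(x,y+\delta)=e^{\pi(x,\delta)}F(x,y)\tag{2}$$
for $\gamma\in\Gamma$ and $\delta\in\Gamma^\vee$. Put $\mathcal P_g=(g^{-1}\times1)^*\mathcal P$. For $g\ne1$ and general $y$, the bundles $\mathcal P$ and $\mathcal P_g$ restrict to different elements of $\operatorname{Pic}^0(X\times\{y\})$. Therefore
$$\operatorname{Hom}_{X\times U^\vee}(\mathcal P,\mathcal P_g)=0\qquad(g\neq1).\tag{3}$$

Fix a reflection $s$ and drop it from the notation. Put $z=\alpha(x)$, $w=\alpha(y)$, $\Lambda=\alpha(\Gamma)$ and $\Lambda'=\alpha(\Gamma^\vee)$. Then
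$$\operatorname{Im}(sy-y,x)=\operatorname{Im}\big((\zeta-1)w\bar z\big)$$
is a nondegenerate real pairing between $z$ and $w$. Let $N\supset\Lambda$ be the lattice dual to $\Lambda'$ for this pairing, and $N'\supset\Lambda'$ the lattice dual to $\Lambda$.

By the definition of $\Gamma^\vee$, the class of $y$ is fixed by $s$ exactly when $w\in N'$. Similarly, the class of $x$ is fixed exactly when $z\in N$. So the two component groups are $N/\Lambda$ and $N'/\Lambda'$, and $\chi$ is a perfect pairing between them. We regard $c$ and $c^\vee$ as functions on these groups.

**Lemma 3.1.** *There is a unique meromorphic function $f_s(x,y)$, depending only on $(z,w)$, with the following properties. It satisfies*
$$f_s(x+\gamma,y)=e^{\pi(y,\,s^{-1}\gamma-\gamma)}f_s(x,y),\qquad f_s(x,y+\delta)=e^{\pi(s^{-1}x-x,\,\delta)}f_s(x,y).\tag{4}$$
*Its poles are at most simple and lie along $z=a\in N$ and $w=b\in N'$, with*
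$$\operatorname{Res}_{z=a}f_s=c(a)\,e^{\pi(\zeta-1)w\bar a},\qquad \operatorname{Res}_{w=b}f_s=-\bar\zeta\,c^\vee(b)\,e^{\pi(\bar\zeta-1)z\bar b}.\tag{5}$$

*Proof.* Let $\theta$ be the odd theta function of $\Lambda$, normalized by
$$\theta'(0)=1,\qquad \theta(z+l)=\pm e^{\pi(z+l/2)\bar l/A}\theta(z)\quad(l\in\Lambda).$$
The symmetric function $\Theta(z,\mu)=\theta(z+\mu)/(\theta(z)\theta(\mu))$ has residue $1$ at $z=0$. It satisfies $\Theta(z+l,\mu)=e^{\pi\mu\bar l/A}\Theta(z,\mu)$.

Put $\mu=A(\zeta-1)w$, so that $\mu\in\Lambda$ exactly when $w\in N'$. Define
$$f_s=\sum_{a\in N/\Lambda}c(a)\,e^{\pi\mu\bar a/A}\,\Theta(z-a,\mu).$$
Each term is independent of the representative $a$. The first formulas in (4) and (5) are immediate.

Under $w\mapsto w+b$ with $b\in N'$, the term indexed by $a$ is multiplied by
$$e^{\pi(\zeta-1)b\bar a}\,e^{\pi(\bar\zeta-1)(z-a)\bar b}=\chi(a,b)\,e^{\pi(\bar\zeta-1)z\bar b}.$$
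Taking $b\in\Lambda'$ gives the second formula in (4). The same term has residue $c(a)/(A(\zeta-1))$ at $w=0$. So the displayed multiplier and (1) give the second formula in (5).

Uniqueness holds because a nontrivial line bundle of degree zero on $\mathbb C/\Lambda$ has no sections. ∎

By uniqueness, $\alpha_s(v)f_s(x,y)$ is independent of $\nu_s$. It is also invariant under the simultaneous action of $G$ on $s,v,x,y$.

## 4. The bimodule

Let $\mathcal M_2[p]$ be defined like $\mathcal M[p]$, but with coefficients meromorphic in $(x,y)\in V\times V$. Form $\mathbb A=G\ltimes\mathcal M_2[p]$, treating $y$ as a central parameter. Let $\tau_\delta^\vee$ be the shift $y\mapsto y+\delta$. Put
$$\mathbb K_1=\{b\in\mathcal M_2[p]:\ \tau_\gamma b=b\,e^{\pi(y,\gamma)},\ \ \tau^\vee_\delta b=b\,e^{\pi(x,\delta)}\},\qquad \mathbb K=\bigoplus_g g\,\mathbb K_1\subset\mathbb A .$$
The space $\mathbb K$ is a left module over $G\ltimes\mathcal D_{\rm rat}$. The elements of $\mathbb K_1$ of order zero are the rational sections of $\mathcal P$.

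The elliptic Dunkl operators are
$$E_v=p_v+\sum_s\alpha_s(v)f_s(x,y)\,s\in\mathbb A .$$
Since $\alpha_s(v)f_s$ is equivariant and depends on $y$ only through $\alpha_s(y)$, they satisfy
$$g^{-1}E_v(gy)\,g=E_{g^{-1}v}(y),\qquad \partial^y_{v'}E_v=\partial^y_vE_{v'}.\tag{6}$$
Let $p_v^\vee$ denote the momenta on the dual side. Define operators on $\mathbb A$, written on the right, by
$$a*\varphi=a\,\varphi(y),\qquad a*g=a(gy)\,g,\qquad a*p^\vee_v=aE_v+\kappa\,\partial_v^ya.\tag{7}$$
They commute with left multiplication by $G\ltimes\mathcal D_{\rm rat}$. We extend the notation additively, with $a*(\varphi s)=(a*\varphi)*s$.

**Lemma 4.1.** *The space $\mathbb K$ is stable under $*\varphi$ for $\varphi\in\mathbb C(X^\vee)$, under $*g$, and under $*(p_v^\vee+\rho^\vee)$ whenever $p_v^\vee+\rho^\vee\in\mathcal D^\vee_{\rm rat}$.*

*Proof.* The first claim is clear. The second follows from the $G$-invariance of $(\,,)$.

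For the third, note that $\rho^\vee(y+\delta)=\rho^\vee(y)+\pi\hbar(v,\delta)$, because $\kappa^\vee=\hbar$. For $b\in\mathbb K_1$, consider
$$bp_v+\kappa\,\partial^y_vb+b\rho^\vee .$$
Under $\tau_\gamma$, the first two summands produce the extra terms $\mp\pi\kappa(v,\gamma)\,b\,e^{\pi(y,\gamma)}$, which cancel. Under $\tau_\delta^\vee$, the extra terms from the first and third summands cancel, because
$$e^{\pi(x,\delta)}p_v=\big(p_v-\pi\hbar(v,\delta)\big)e^{\pi(x,\delta)}.$$
So this element lies in $\mathbb K_1$. Finally, (4) says that $s^{-1}(bf_s)s\in\mathbb K_1$, so $bf_ss\in s\mathbb K_1$. ∎

The next lemma is the main computation.

**Lemma 4.2.** *Let $D$ and $D^\vee$ be Dunkl operators on $U$ and $U^\vee$ with the same symbol $v$. For every $F\in\mathcal P(U\times U^\vee)$,*
$$F*D^\vee-DF\ \in\ \mathbb CG\cdot\mathcal P(U\times U^\vee).$$

*Proof.* The difference lies in $\mathbb K$ by Lemma 4.1, and it has order zero. So it suffices to show that its coefficients are holomorphic over $U\times U^\vee$.

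The coefficient of $1$ is $\kappa\partial_v^yF-\hbar\partial_v^xF+(\rho^\vee-\rho)F$, which is holomorphic. The coefficient of a reflection $s$ is
$$\alpha_s(v)f_s(x,y)F(x,y)+\varphi_s^\vee(sy)F(x,sy)-\varphi_s(x)F(s^{-1}x,y).$$
It has at most simple poles, along $z=a\in N$ and $w=b\in N'$.

On $z=a$, the vector $s^{-1}x-x=(\bar\zeta-1)a\nu$ lies in $\Gamma$. By (2),
$$F(s^{-1}x,y)=e^{\pi(\zeta-1)w\bar a}F(x,y)$$
there. By (5), the residues of the first and third terms cancel.

On $w=b$, the vector $sy-y=(\zeta-1)b\nu$ lies in $\Gamma^\vee$. By (2),
$$F(x,sy)=e^{\pi(\bar\zeta-1)z\bar b}F(x,y)$$
there. Since $\alpha(sy)=\zeta w$ and $\zeta b\equiv b\pmod{\Lambda'}$, the function $\varphi_s^\vee(sy)$ has residue $\bar\zeta\,c^\vee(b)\alpha_s(v)$ at $w=b$. By (5), the residues of the first and second terms cancel.

A meromorphic function with no polar divisor is holomorphic. ∎

Define $K(U\times U^\vee)=H(U)\cdot\mathcal P(U\times U^\vee)\subset\mathbb K$.

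**Proposition 4.3.** *The formulas (7) make $K$ an $(H,H^\vee)$-bimodule. On every $U\times U^\vee$, the two action maps*
$$H\otimes_{\mathcal O_X}\mathcal P\longrightarrow K\longleftarrow\mathcal P\otimes_{\mathcal O_{X^\vee}}H^\vee$$
*are filtered isomorphisms.*

*Proof.* By (F1), the associated graded of $H\otimes\mathcal P$ is $\mathbb CG\otimes SV\otimes\mathcal P$, which embeds in $\operatorname{gr}\mathbb A$. So the left map is a filtered isomorphism for the order filtration. By Lemma 4.2 and left $H$-linearity, $K$ is stable under $*\mathcal O(U^\vee)$, $*G$ and all $*D^\vee$.

Next we check that the $E_v$ commute. This is a theorem of [BFV, EM], and we include a proof in our normalization. The function $f_s$ depends on $x$ only through $\alpha_s(x)$, and $v-sv=(1-\zeta_s)\alpha_s(v)\nu_s$. Hence
$$[p_v,\alpha_s(v')f_ss]=[p_{v'},\alpha_s(v)f_ss].$$
It follows that $[E_v,E_{v'}]=\sum_gR_g\,g$ has order zero. Moreover $R_1=0$, since $\alpha_s$ and $\alpha_{s^{-1}}$ are proportional.

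Take $U^\vee$ in the free locus, small enough to carry the sections $\xi_v^\vee$ of §2. These are Dunkl operators there. By (6), the commutator of $*\xi^\vee_v$ and $*\xi^\vee_{v'}$ is right multiplication by $[E_v,E_{v'}]$. It preserves $K(U\times U^\vee)$ for every $U$. So $R_g$ is a regular homomorphism $\mathcal P\to\mathcal P_g$ on $X\times U^\vee$, and $R_g=0$ by (3).

Together with (6), this shows that the operators $*p_v^\vee$ commute and are $G$-equivariant. Also
$$(a*p_v^\vee)*\varphi-(a*\varphi)*p_v^\vee=-\kappa\,a\,\partial_v\varphi=a*(\hbar^\vee\partial_v\varphi).$$
The relations involving only $G$ and functions are immediate. Thus (7) is a right action of $G\ltimes\mathcal M[p^\vee]$ on $\mathbb A$. The subalgebra $H^\vee(U^\vee)$ preserves $K(U\times U^\vee)$.

By Lemma 4.2, $*D^\vee$ acts on $\operatorname{gr}K$ as right multiplication by the symbol of $D^\vee$. So the associated graded of the right map is
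$$F\otimes qg\longmapsto g\cdot g^{-1}(q)\,F(gx,gy)\qquad(q\in SV).$$
This is bijective. ∎

## 5. Proof of Theorem A

The remaining argument is formal and is in the spirit of [PR].

Let $\mathrm{For}$ be the forgetful functor from $H$-modules to $\mathcal O_X$-modules, and let $\mathrm{Ind}=H\otimes_{\mathcal O_X}-$ be its left adjoint. Both are exact, by (F1). We use the same notation on $X^\vee$.

Fix a finite cover of $X^\vee$ by invariant affine open sets, with intersections $U_I^\vee$. For a complex $M$ of $H^\vee$-modules, let $\Phi(M)(U)$ be the total Čech complex with terms
$$K(U\times U_I^\vee)\otimes_{H^\vee(U_I^\vee)}M(U_I^\vee)=\mathcal P(U\times U_I^\vee)\otimes_{\mathcal O(U_I^\vee)}M(U_I^\vee).$$
This is a complex of quasi-coherent $H$-modules. The construction preserves quasi-isomorphisms and direct sums.

The right-hand side computes the Fourier–Mukai equivalence $\mathcal S:D(\mathcal O_{X^\vee})\to D(\mathcal O_X)$ of [M]. The two isomorphisms of Proposition 4.3 give
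$$\mathrm{For}\circ\Phi\cong\mathcal S\circ\mathrm{For},\qquad \Phi\circ\mathrm{Ind}\cong\mathrm{Ind}\circ\mathcal S .$$
They are compatible with the adjunction units, since both units come from the inclusion $\mathcal P\subset K$. Under adjunction, the map
$$\Phi:\operatorname{Hom}(\mathrm{Ind}\,Q,M)\to\operatorname{Hom}(\Phi\,\mathrm{Ind}\,Q,\Phi M)$$
therefore becomes the bijection
$$\mathcal S:\operatorname{Hom}(Q,\mathrm{For}\,M)\to\operatorname{Hom}(\mathcal SQ,\mathcal S\,\mathrm{For}\,M).$$

The functor $\mathrm{For}$ detects zero objects and preserves sums. So $\mathrm{Ind}$ takes a compact generator to a compact generator. In particular, on either side, the smallest triangulated subcategory closed under sums and containing all $\mathrm{Ind}\,Q$ is the whole category.

Hence $\Phi$ is fully faithful. Its image is closed under sums and cones and contains every $\mathrm{Ind}\,\mathcal SQ$. So $\Phi$ is an equivalence.

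Finally, $\Phi$ and $\Phi^{-1}$ have finite cohomological amplitude, because $\mathcal S$ and $\mathcal S^{-1}$ do. For coherent $Q$, they take $\mathrm{Ind}\,Q$ to a bounded complex with coherent cohomology. The algebras are locally noetherian, so every coherent module has a left resolution by such modules $\mathrm{Ind}\,Q$. Both functors therefore preserve bounded complexes with coherent cohomology. ∎

If $M$ is supported on a finite subset of $U^\vee$, the Čech complex has cohomology only in degree zero. In that case
$$\Phi(M)(U)=K(U\times U^\vee)\otimes_{H^\vee(U^\vee)}M(U^\vee).$$

## 6. Proof of Theorem B

Let $\mathbb C_0$ be the skyscraper sheaf at $0\in X^\vee$, with trivial $G$-action. Consider the Verma module
$$\Delta=H^\vee\otimes_{G\ltimes\mathcal O}\mathbb C_0 .$$
It is supported at $0$, and $\operatorname{gr}\Delta=SV$.

By (2), $\mathcal P|_{X\times0}=\mathcal O_X$. So setting $y=0$ turns $K$ into $H$, and turns $*g$ into right multiplication by $g$. Hence $\Phi(\Delta)=H\mathbf e$. Theorem A gives
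$$\operatorname{End}(\Delta)\cong\Gamma(\mathbf eH\mathbf e)^{\rm op}.$$

An endomorphism of $\Delta$ is determined by the image of the generator $1$, which lies in $\mathbf e\Delta$. By (F3), $\mathbf e\Delta=Z^\vee(U^\vee)\cdot1$ for any $U^\vee\ni0$. So $Z^\vee(U^\vee)\to\operatorname{End}\Delta$ is surjective, and $\operatorname{End}\Delta\cong\mathbf e\Delta$ has associated graded $(SV)^G$.

By Chevalley's theorem, $\operatorname{End}\Delta$ is a polynomial ring in $n$ variables, and $\Delta$ is free of rank $|G|$ over it. Put $\mathrm{Op}=\operatorname{Spec}\operatorname{End}\Delta$. This is a closed subscheme of $Y^\natural$ lying over $0\in X^\vee/G$. Tensoring with $K$ gives
$$\Phi(\Delta/\mathfrak m_\lambda\Delta)=H\mathbf e/H\mathbf e\,\mathfrak m_\lambda .\qquad∎$$

This argument does not use (F4). It explains the existence and commutativity of the quantum Hamiltonians: they come from the centre of the dual algebra.

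## 7. Proof of Theorem C

**Part 1.** By (F3) and (F4), $\operatorname{gr}Z(U)=(\mathcal O(U)\otimes SV)^G$ and $\operatorname{gr}\mathcal O(B)=(SV)^G$. The module $SV$ is free of rank $|G|$ over $(SV)^G$. Therefore $h$ is flat, and $Y\to X/G\times B$ is finite of degree $|G|$. So $h$ is projective. Its fibres are connected because $h_*\mathcal O_Y=\mathcal O_B$.

Let $I\subset Z$ be the ideal of the locus where $Y$ is singular or its Poisson structure is degenerate. We show that this locus does not dominate $B$.

The ideal $I$ is nonzero and Poisson, so the same holds for $\operatorname{gr}I$ on $(X\times V^*)/G$. The free locus there is connected and symplectic, so it does not meet the zero set of $\operatorname{gr}I$. Choose a nonzero homogeneous $q\in(SV)^G$ vanishing at all points of $V^*$ with nontrivial stabilizer. Then a power of $q$ kills $\operatorname{gr}(Z/I)$.

Since $X/G$ is projective, $\Gamma(\operatorname{gr}(Z/I))$ is a finitely generated torsion $(SV)^G$-module. The global sections of $Z/I$ of order at most $d$ therefore form a space of dimension $O(d^{n-1})$. For $Z$ this dimension grows like $d^n$. Hence $I$ contains a nonzero function on $B$, as claimed.

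By generic smoothness, there is a dense open set $B^\circ\subset B$ over which $Y$ is smooth and symplectic and $h$ is smooth. On a fibre over $B^\circ$, the Hamiltonians give $n$ commuting, everywhere independent vector fields. The fibre is connected and projective of dimension $n$. So their flows make it a torsor under an abelian variety.

**Part 2.** Let $t\in\Gamma(Z)$. We construct $t^\vee\in\Gamma(Z^\vee)$ such that $tk=k*t^\vee$ for all $k\in K$.

For any $t^\vee$, the map $\psi(k)=tk-k*t^\vee$ is a bimodule endomorphism. Suppose that $\psi(\mathcal P)$ has order at most $d$. The leading term of $\psi$ is an $\mathcal O_{X\times X^\vee}$-linear map
$$\mathcal P\longrightarrow\operatorname{gr}_dK=\bigoplus_g(S^dV\otimes\mathcal P_g)\,g .$$
By (3), it is multiplication by some $q\in S^dV$. Since $\psi$ commutes with $k\mapsto g^{-1}(k*g)$, the element $q$ is $G$-invariant.

By (F4), we can add to $t^\vee$ a global section with symbol $q$, and this lowers $d$. After finitely many steps $\psi(\mathcal P)=0$, and so $\psi=0$.

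By Proposition 4.3, $K$ is faithful on both sides, so $t^\vee$ is unique. The same argument recovers $t$ from $t^\vee$. We obtain an algebra isomorphism $\Gamma(Z)\cong\Gamma(Z^\vee)$ over which $\Phi$ is linear.

For any $b$, the algebras $H/\mathfrak m_bH$ and $H^\vee/\mathfrak m_bH^\vee$ are locally free over the structure sheaves, by (F1) and (F4). The bimodule $K/\mathfrak m_bK$ inherits the two isomorphisms of Proposition 4.3. So §5 applies to it unchanged.

**Part 3.** By part 2, $K$ is a sheaf on $W=Y\times_BY^\vee$. Shrink $B^\circ$ so that it works for both systems. Then $W^\circ=W|_{B^\circ}$ is smooth and irreducible of dimension $3n$.

Since $\operatorname{gr}K=\mathbb CG\otimes SV\otimes\mathcal P$, the sheaf $K$ is a vector bundle of rank $|G|^2$ on $X\times X^\vee\times B$. Both this variety and $W$ are finite of degree $|G|^2$ over $X/G\times X^\vee/G\times B$. So $K$ is maximal Cohen–Macaulay on $W$. Consequently it is locally free of rank $|G|^2$ on $W^\circ$.

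By (F3), on $W^\circ$ we have
$$K=H\mathbf e\otimes\mathbf eK\mathbf e\otimes\mathbf eH^\vee,$$
and the outer factors have rank $|G|$. Hence $\mathcal L=\mathbf eK\mathbf e$ is a line bundle on $W^\circ$.

Let $b\in B^\circ$ and $\lambda\in Y_b^\vee$. The functor $\Phi$ takes the simple $H^\vee$-module at $\lambda$ to $H\mathbf e\otimes\mathcal L|_{Y_b\times\{\lambda\}}$. Since $\Phi$ is an equivalence, the morphism $Y_b^\vee\to\operatorname{Pic}(Y_b)$ defined by $\mathcal L$ is injective. Its source and each component of its target are smooth, connected and projective of dimension $n$. It is therefore an isomorphism onto a component.

**Part 4** follows from Theorem A and the Morita equivalence in (F3). ∎

## 8. Proof of Theorem D

### 8.1. Parameters

The group generated by the $u_{T,j}$ is free abelian. So there is a homomorphism $\ell$ from it to $\mathbb C$ with $e^{2\pi i\ell(u)}=u$. Put $r_{T,j}=m_T\,\ell(u_{T,j})$. Define $\eta(T)$, $c(s,T)$ and $\kappa$ by
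$$r_{T,j}=\eta(T)-\sum_{1\ne s\in G_T}c(s,T)\,\zeta_s^{\,j},\qquad \kappa=\frac1n\sum_T\frac{\eta(T)}{A_{s_T}}.\tag{8}$$
The first equations have a unique solution, by Fourier inversion on $G_T$.

Let $\mathcal R$ be the $\mathbb Q$-span of the $r_{T,j}$. If $\ell(u)\in\mathbb Z$, then $u=1$ and so $\ell(u)=0$. Hence
$$\mathcal R\cap\mathbb Q=0.\tag{9}$$

Let $H=H_{1,\kappa,c}(X)$. For $T$ lifted by $\{\alpha=a\}$, put, in the notation of §3,
$$\omega_T=\Big(\frac{\theta'}{\theta}(\alpha(x)-a)+\frac{\pi\bar a}{A}\Big)\,d\alpha .$$
This closed form depends only on $T$. Translation by $\gamma$ adds $\pi\alpha(v)\overline{\alpha(\gamma)}/A$ to $\omega_T(v)$. By Schur's lemma and (8), it therefore adds $\pi\kappa(v,\gamma)$ to $\sum_T\eta(T)\omega_T(v)$.

It follows that the operators
$$\nabla_v=p_v+\sum_T\eta(T)\,\omega_T(v)$$
lie in $\mathcal D_{\rm rat}$. They commute and are $G$-equivariant. They identify $H|_{X_{\rm reg}}$ with $G\ltimes D_{X_{\rm reg}}$.

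Let $z_T$ be a linear local equation of $T$. For a Dunkl operator $D$ with symbol $v$, we have locally
$$\nabla_v=D+\sum_T\frac{\partial_vz_T}{z_T}\Big(\eta(T)-\sum_{1\neq s\in G_T}c(s,T)s\Big)+(\text{terms of order zero with regular coefficients}).\tag{10}$$

### 8.2. Riemann–Hilbert

Let $\mathcal C$ be the category of $H$-modules that are coherent and reflexive over $\mathcal O_X$. Regularity of sections of a reflexive sheaf can be checked in codimension one. So, by (10), an object of $\mathcal C$ is the same as a $G$-equivariant reflexive sheaf $M$ with an equivariant flat connection on $X_{\rm reg}$ satisfying the following condition.

(∗) At the general point of each $T$, the connection is logarithmic. Its residue is $r_{T,j}$ on the $e^{2\pi ij/m_T}$-eigenspace of $s_T$ in $M|_T$.

**Lemma 8.1.** *Monodromy is an equivalence from $\mathcal C$ to the category of finite-dimensional $\mathscr H_u$-modules.*

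*Proof.* By (9), the $r_{T,j}$ lie in a set $\Xi$ of representatives for $\mathbb C/\mathbb Z$. Consider an equivariant logarithmic flat connection whose residue eigenvalues lie in $\Xi$. Near a general point of $T$, it has the form $d+\mathrm{Res}\,dz_T/z_T$, where $\mathrm{Res}$ and $s_T$ act by commuting constant matrices. A joint eigenvector with eigenvalues $(r,e^{2\pi ij/m_T})$, multiplied by $z_T^{-r}$, is horizontal. On this section $\sigma_T$ acts by
$$e^{2\pi i(j+r)/m_T}.\tag{11}$$
Thus (∗) implies the Hecke relation.

By Deligne [De, II.5.4], a local system on $X_{\rm reg}$ extends uniquely and functorially across the smooth locus of $\bigcup T$, with residue eigenvalues in $\Xi$. The extension is algebraic, by GAGA on a log resolution. Its direct image to $X$ is coherent and reflexive. Morphisms of reflexive sheaves extend across codimension two and are algebraic by GAGA. This proves full faithfulness.

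Now start from an $\mathscr H_u$-module and take this extension. By (9), the roots of the Hecke relation are distinct. So $\sigma_T$ is semisimple, and hence so is $\mathrm{Res}$. Each eigenvalue (11) equals $e^{2\pi i(j'+r_{T,j'})/m_T}$ for some $j'$. Since $r\in\Xi$, this forces $r=r_{T,j'}$ and then $j=j'$. So (∗) holds. ∎

### 8.3. The underlying bundles are homogeneous

We need a residue formula of the type in [EV, Appendix B], without a normal crossing assumption.

**Lemma 8.2.** *Let $\iota_i:C_i\hookrightarrow\Sigma$ be smooth divisors without common components in a smooth projective variety. Let $\mathcal E$ be a vector bundle with a connection locally of the form*
$$d+\sum_iR_i\,\frac{dz_i}{z_i}+(\text{regular}),$$
*where $z_i$ defines $C_i$ and $R_i$ is regular. Suppose that $\mathcal E|_{C_i}=\bigoplus_j\mathcal E_{ij}$, and that $R_i$ acts on $\mathcal E_{ij}$ by a constant $r_{ij}$. Then, for $k\geq1$,*
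$$k\operatorname{ch}_k(\mathcal E)=-\sum_{i,j}r_{ij}\,\iota_{i*}\operatorname{ch}_{k-1}(\mathcal E_{ij}).$$

*Proof.* Removing the polar terms gives local regular connections. Their differences represent the Atiyah class $\mathrm{at}$, which we normalize by $\operatorname{tr}(\mathrm{at}^k)=k!\operatorname{ch}_k$. Thus
$$\mathrm{at}=-\sum_i\partial_i(R_i|_{C_i}),$$
where $\partial_i$ is the connecting map of the residue sequence of $C_i$, tensored with $\mathcal End\,\mathcal E$. Multiply by $\mathrm{at}^{k-1}$ and take traces. The connecting map of
$$0\to\Omega^k_\Sigma\to\Omega_\Sigma^k(\log C_i)\to\Omega_{C_i}^{k-1}\to0$$
is the Gysin map. So
$$\operatorname{tr}(\mathrm{at}^k)=-\sum_i\iota_{i*}\operatorname{tr}\big(R_i\,\mathrm{at}(\mathcal E|_{C_i})^{k-1}\big).$$
The Atiyah class of a direct sum is block diagonal, and the formula follows. ∎

**Lemma 8.3.** *As an $\mathcal O_X$-module, every $M\in\mathcal C$ is an iterated extension of line bundles in $\operatorname{Pic}^0(X)$.*

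*Proof.* Fix a $G$-invariant very ample class $\varpi$. A reflexive sheaf is locally free outside codimension three. Let $\Sigma=X$ if $n\le2$, and otherwise let $\Sigma$ be a general complete intersection surface of class $\varpi^{n-2}$. By (10), Lemma 8.2 applies to $M|_\Sigma$.

It shows that the rational numbers $c_1(M)\varpi^{n-1}$ and, for $n\ge2$, $\operatorname{ch}_2(M)\varpi^{n-2}$ lie in $\mathcal R$. By (9), they vanish.

Let $M_1\subset M$ be the maximal destabilizing subsheaf for slope stability. It is $G$-stable and saturated, hence reflexive. Two Dunkl operators with the same symbol differ by an element of $G\ltimes\mathcal O$. Their commutators with functions also lie in $G\ltimes\mathcal O$. So the Dunkl operators with symbol $v$ induce a global $\mathcal O_X$-linear map $M_1\to M/M_1$. This map is zero, by comparison of slopes.

Thus $M_1\in\mathcal C$, and it too has degree zero. So $M$ is semistable.

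By Simpson's theorem [S, Theorem 2], a semistable reflexive sheaf with these Chern numbers zero is a vector bundle, and is an iterated extension of stable bundles with vanishing Chern classes. By the Narasimhan–Seshadri and Donaldson–Uhlenbeck–Yau theorems, such stable bundles come from irreducible unitary representations of $\pi_1(X)$. Since $\pi_1(X)$ is a lattice, they are line bundles in $\operatorname{Pic}^0(X)$. ∎

### 8.4. Conclusion

The transform $\mathcal S$ identifies finite length sheaves on $X^\vee$ with iterated extensions of line bundles in $\operatorname{Pic}^0(X)$, and takes length to rank [M]. By Theorem A and Lemma 8.3, $\Phi$ identifies the $H^\vee$-modules of finite length over $\mathcal O_{X^\vee}$ with $\mathcal C$. Decompose these modules by support, and apply (F2) and Lemma 8.1. This gives the equivalence and the dimension formula of Theorem D.

Suppose $\kappa\ne0$. The Euler element of $\mathsf H_{-\kappa,c_y^\vee}$ shows that $V^*$ acts nilpotently on every finite-dimensional module. It also shows that the finite-dimensional irreducibles lie in category $\mathcal O$, so there are finitely many for each $y$. If $V^{G_y}\ne0$, the algebra contains a Weyl algebra and has none. Only finitely many $y\in X^\vee$ have $V^{G_y}=0$.

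Suppose $\kappa=0$. Then $H^\vee$ is finite over its centre, so central characters give a finite-to-one surjection onto $Y^\natural$. The statement about smooth points is (F3). Finally, $H^\vee(U^\vee)$ embeds in the algebra of $|G|\times|G|$ matrices over the function field of $Y^\natural$. By the Amitsur–Levitzki theorem, its finite-dimensional irreducible modules have dimension at most $|G|$. ∎
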